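\documentclass[12pt]{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Invasion Speed of the Fredrickson-Andersen Model at Low Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the speed at which vacancies spread in the one-spin facilitated Fredrickson-Andersen model on $\Z^d$, $d\geq 2$, as their equilibrium density $q$ tends to zero. The invaded region is asymptotically a Euclidean ball. Its radius grows at speed $\sqrt{4\pi q^3/\log(1/q)}$ for $d=2$ and $\sqrt{\kappa_d q^3}$ for $d\geq 3$, where $\kappa_d$ is an explicit lattice capacity. We show that equilibrium is established at the same speed, and we obtain the sharp low temperature constant in the mixing time on large tori.
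\end{abstract}

\section{Introduction}
Let $d\geq 2$, $0<q<\frac12$ and $p:=1-q$. A configuration is a set $\eta\subset\Z^d$, whose elements are called vacancies. Every site $x$ carries two independent Poisson clocks, $(x,+)$ with rate $q$ and $(x,-)$ with rate $p$. If $x$ has a nearest neighbour in $\eta$, a ring of $(x,+)$ replaces $\eta$ by $\eta\cup\{x\}$ and a ring of $(x,-)$ replaces it by $\eta\setminus\{x\}$. Otherwise the ring has no effect. The resulting process $\eta_t$ is the one-spin facilitated Fredrickson-Andersen model (FA-1f) of glassy dynamics \cite{FA}. It is reversible for the product measure $\mu$ under which each site is vacant with probability $q$. We write
\begin{align*}
V_t:=\bigcup_{t'\leq t}\eta_{t'},\qquad B(r):=\{x\in\Z^d:|x|\leq r\},
\end{align*}
where $|\cdot|$ is the Euclidean norm. Low temperature corresponds to $q\to0$.

For the stationary process, the exponent with which the relaxation time diverges was found in \cite{CMRT,S}, see also the monograph \cite{HT}. Out of equilibrium the main obstacle is that the process is not attractive, and the published results concern large $q$. Convergence to $\mu$ was proved for $q>\frac12$ in \cite{BCMRT}. In one dimension and for $q$ above a threshold, the front has a velocity \cite{BDT} and there is cutoff \cite{E}. In higher dimensions, a linear mixing time was obtained for $q$ close to one in \cite{HFT}. The corresponding questions for small $q$ are posed as open problems in \cite{MST}. Recent progress at all densities \cite{C} concerns oriented constraints, which excludes FA-1f.

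In the physics literature, the vacancies at small $q$ are described as particles which diffuse, branch and coalesce, see \cite{JMS}. The purpose of this paper is to derive the speed of invasion from the microscopic dynamics, including its constant. For $d\geq3$ let
\begin{align}
\label{Eq:Capacity}
\kappa_d:=\inf\Big\{\sum_{\{z,z'\}}w_{zz'}\big(\varphi(z)-\varphi(z')\big)^2:\ \varphi\text{ finitely supported},\ \varphi(z)=1\text{ for }|z|_1\leq1\Big\}.
\end{align}
The sum runs over the edges of $\Z^d$, with $w_{zz'}:=\frac23$ if $\{|z|_1,|z'|_1\}=\{1,2\}$ and $w_{zz'}:=1$ otherwise. By transience $\kappa_d>0$. We define an effective branching rate and a speed by
\begin{align}
\label{Eq:Speed}
\lambda:=\begin{cases}\frac{2\pi q^2}{\log(1/q)},&d=2,\\[1mm] \frac{\kappa_d}{2}q^2,&d\geq3,\end{cases}
\qquad\qquad
v:=\sqrt{2q\lambda}=\begin{cases}\sqrt{\frac{4\pi q^3}{\log(1/q)}},&d=2,\\[1mm] \sqrt{\kappa_d}\,q^{3/2},&d\geq3.\end{cases}
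\end{align}

\begin{thm}
\label{Th:Speed}
For $d\geq2$ and $0<\epsilon<1$ there exists $q_0>0$ such that, for $q<q_0$ and every finite non-empty $\eta_0$, almost surely
\begin{align*}
B\big((1-\epsilon)vt\big)\subset V_t\subset B\big((1+\epsilon)vt\big)\qquad\text{for all large }t.
\end{align*}
\end{thm}

The closest results concern the biased voter model. It has a limit shape \cite{BG}, and its speed under weak selection was computed in \cite{DFL} by approximating the dual process with a branching Brownian motion, as in \cite{DZ}. We use the same limiting object. The biased voter model and its dual are monotone, so unwanted particles can be deleted. This is not possible for FA-1f, and most of our work goes into showing that the approximation holds uniformly in the surrounding configuration.

The next result states that the invaded region is in equilibrium as a whole.

\begin{thm}
\label{Th:Equilibrium}
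For $d\geq2$ and $0<\epsilon<1$ there exists $q_0>0$ such that, for $q<q_0$ and every non-empty $\eta_0$, finite or not, the total variation distance between the law of $\eta_t\cap B((1-\epsilon)vt)$ and the corresponding marginal of $\mu$ tends to zero as $t\to\infty$.
\end{thm}

By Theorem \ref{Th:Speed}, the factor $1-\epsilon$ cannot be replaced by $1+\epsilon$ when $\eta_0$ is finite. Finally, consider the process on the non-empty subsets of the torus $(\Z/L\Z)^d$. Let $t_{\mathrm{mix}}(L,\alpha)$ be the first time at which its total variation distance from equilibrium is at most $\alpha$ for every initial state.

\begin{thm}
\label{Th:Mixing}
For $d\geq2$ and $0<\epsilon<1$ there exists $q_0>0$ such that, for $q<q_0$, $0<\alpha<1$ and all sufficiently large $L$,
\begin{align*}
(1-\epsilon)\frac{\sqrt d\,L}{2v}\leq t_{\mathrm{mix}}(L,\alpha)\leq(1+\epsilon)\frac{\sqrt d\,L}{2v}.
\end{align*}
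\end{thm}

In all three statements the limit $t\to\infty$ or $L\to\infty$ is taken at fixed $q$. We do not prove the existence of an exact limit shape or of cutoff at fixed $q$, and we do not treat $d=1$.

Our main tool is a many-particle functional built from the exact solution of a two-particle problem. Corrections by two-body solutions are an established device for dilute Bose gases \cite{D,Bro} and for coagulating particles \cite{HR}. Here the correction is summed over an optimal matching of the particles. This makes the functional monotone under the removal of particles, although the dynamics is not monotone. It yields both the sharp upper bound on the speed and the a priori density bound needed for the lower bound.

Throughout, $\ell:=\log(1/q)$ and $q$ is sufficiently small. Until Subsection \ref{Subsec:Speed}, configurations are finite, constants $c,C>0$ depend only on $d$, and $o(1)$ refers to $q\to0$. A quantity is \emph{negligible} if it is $O(q^n)$ for every $n$. All estimates are uniform in the initial configuration. Standard facts on simple random walk, its Green function and its potential kernel can be found in \cite{LL}.

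\section{The two-particle Problem}
\label{Sec:Two}
A \emph{cell} is a vertex $\{y\}$ or an edge $\{x,y\}$ of $\Z^d$. When measuring distances we identify a cell with its midpoint. We set $\chi(a):=1$ for edges and $\chi(a):=0$ for vertices. A ring $\omega=(x,\pm)$, whose rate we denote by $\nu_\omega$, acts on cells by
\begin{align*}
(x,+)\{y\}:=\{x,y\},\qquad (x,-)\{x,y\}:=\{y\}\qquad\text{for all neighbours $y$ of $x$},
\end{align*}
and fixes all other cells. Applying the successive rings to a cell gives the \emph{free walk} $Y_t$, with generator $\mathcal L_1$. For $f:\Z^d\to\mathbb R$ let $\bar f(a)$ be the average of $f$ over $a$, and let $\Delta f(y):=\sum_{|x-y|=1}(f(x)-f(y))$. For $\alpha\geq0$ we compute
\begin{align}
\label{Eq:Free}
\mathcal L_1\big[(1+\alpha\chi)\bar f\,\big](a)=\begin{cases}(1+\alpha)\frac q2\Delta f(y)+2dq\alpha f(y),&a=\{y\},\\ -2p\alpha\bar f(a),&a\text{ an edge}.\end{cases}
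\end{align}
Taking $\alpha=0$ and $f(x)=e^{\pm x_i/r}$, the maximal inequality gives for $r,j\geq1$
\begin{align}
\label{Eq:Tail}
\Prob\Big(\sup_{t\leq\tau_r}|Y_t-Y_0|\geq jr\Big)\leq Ce^{-cj},\qquad\text{where }\tau_r:=r^2/q.
\end{align}

The set $P(\eta)$ of \emph{particles} of $\eta$ consists of the isolated vacancies and of the edges with two vacant endpoints. By inspection, a ring $\omega$ changes $P(\eta)$ as follows.
\begin{itemize}
\item Every particle $a$ moves to $\omega a$. This map is injective on $P(\eta)$.
\item A particle which has moved from an edge to a vertex $y$ \emph{dies} if $y$ still has a vacant neighbour.
\item If $\omega=(x,+)$ and $x\notin\eta$, a particle $\{x,y\}$ is \emph{born} for each neighbour $y$ of $x$ which was a non-isolated vacancy.
\end{itemize}
In particular, each particle follows a free walk until it dies.

We call $(x,+)$ \emph{fertile} for an edge $a$ if $x\notin a$ is a neighbour of some $y\in a$, and we then write $\{x,y\}\sim a$. Each edge has $4d-2$ fertile rings. For a newborn $\{x,y\}$ we choose as \emph{parent} an edge particle containing $y$. The ring is fertile for the parent and does not move it, and different newborns have different parents. A free walk spends an expected time of at most $C(1+qt)$ on edges before time $t$. Hence
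\begin{align}
\label{Eq:Fertile}
\Prob(\text{some ring before time $t$ is fertile for }Y)\leq Cq(1+qt).
\end{align}

Two cells are \emph{compatible} if they are distinct and, in case one of them is a vertex $y$, the other contains neither $y$ nor a neighbour of $y$. Distinct particles are always compatible. Under $\Prob_{a,b}$ let $Y,Y'$ be free walks which start from $a,b$ and use the same clocks. Let $\sigma$ be the first time at which they are incompatible, and $\sigma'$ the time of the first ring which is fertile for one of them.

We will use the scales
\begin{align}
\label{Eq:Scales}
R:=(q\ell^2)^{-1/d},\qquad s:=\big(q^{-1/2}\ell^{-k}\big)^{\frac1{2d-3}},\qquad \tau:=\tau_s=s^2/q.
\end{align}
Here $k\geq10$ is a constant depending only on $d$, which is fixed in the proof of Lemma \ref{Lem:Step}. Exponents in bounds of the form $\ell^C$ never depend on $k$. Note that
\begin{align*}
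qs^2\leq\ell^{-2k},\qquad c/\ell\leq\lambda/q^2\leq C,\qquad \lambda\tau\leq Cqs^2.
\end{align*}
The following two lemmas contain all we need about pairs. They are proved in Appendix \ref{App:Pair}.

\begin{lem}
\label{Lem:Meeting}
Let $\ell\leq r\leq R$ and $|a-b|\leq r$. With $\Prob_{a,b}$-probability at least $cr^{2-d}/\ell$, we have $\sigma\leq\tau_r$ and $\sigma<\sigma'$, and both walks stay within distance $r\ell^2$ of $a$ up to time $\sigma$.
\end{lem}

\begin{lem}
\label{Lem:Survival}
For an edge $a$, uniformly in $\tau/\ell^2\leq t\leq\tau$,
\begin{align*}
dq^2\sum_{a'\sim a}\Prob_{a,a'}(\sigma>t)=(1+o(1))\lambda.
\end{align*}
The same holds if we also require that $Y_t$ and $Y'_t$ are vertices at distance at least $s/\ell^3$.
\end{lem}

Let now $h$ be a positive function on cells with $\mathcal L_1h\leq h/\tau_r$. We define its \emph{pair correction on the scale $r$} as
\begin{align}
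\label{Eq:Phi}
\Phi(a,b):=\E_{a,b}\Big[e^{-\sigma/\tau_r}\min\{h(Y_\sigma),h(Y'_\sigma)\};\ \sigma<\sigma'\Big].
\end{align}
For a function $\Psi$ of two cells, let $\Psi^\omega(a,b):=0$ if $\omega$ is fertile for $a$ or $b$, and $\Psi^\omega(a,b):=\Psi(\omega a,\omega b)$ otherwise. Optional stopping and conditioning on the first ring give, respectively,
\begin{align}
\label{Eq:Phi_Equation}
0\leq\Phi(a,b)\leq\min\{h(a),h(b)\},\qquad
\sum_\omega\nu_\omega(\Phi^\omega-\Phi)=\frac{\Phi}{\tau_r}\quad\text{on compatible pairs}.
\end{align}

\section{The many-particle Functional}
Let $h>0$ be a function on cells, and let $\Psi$ be symmetric with $0\leq\Psi(a,b)\leq\min\{h(a),h(b)\}$. For a finite set $P$ of cells define
\begin{align}
\label{Eq:W}
W(P):=\sum_{a\in P}h(a)-\max_M\sum_{\{a,b\}\in M}\Psi(a,b),
\end{align}
where $M$ runs over the matchings of $P$, that is, the families of disjoint pairs. We write $W(\eta):=W(P(\eta))$. We denote by $\eta^\omega$ the configuration after the ring $\omega$, and by $\mathcal L$ the generator of FA-1f.

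\begin{lem}
\label{Lem:Lift}
We have $\frac12\sum_{a\in P}h(a)\leq W(P)\leq\sum_{a\in P}h(a)$. If $M$ is optimal for $P(\eta)$, then $W(\eta^\omega)-W(\eta)\leq\delta_\omega$, where
\begin{align}
\label{Eq:Delta}
\delta_\omega:=\sum_{a\in P(\eta)}\big(h(\omega a)-h(a)\big)-\sum_{\{a,b\}\in M}(\Psi^\omega-\Psi)(a,b)+\sum_{(a,a')}\big(h(a')-\Psi(a,a')\big).
\end{align}
The last sum runs over the newborns $a'$ with their parents $a$.
\end{lem}
\begin{proof}
The first statement follows from $\Psi(a,b)\leq\frac12(h(a)+h(b))$. Adding a cell $a$ to $P$ increases the maximum in Eq.~(\ref{Eq:W}) by at most $h(a)$, so $W$ is increasing in $P$. We may therefore ignore the deaths, and bound $W(\eta^\omega)$ by the value of $W$ on the union of $\omega P(\eta)$ and the newborns. On this set we use the following matching. We discard the pairs of $M$ containing a cell for which $\omega$ is fertile, we move the remaining pairs by $\omega$, and we pair each newborn with its parent. This gives Eq.~(\ref{Eq:Delta}).
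\end{proof}

The first application is an upper bound on the speed.

\begin{lem}
\label{Lem:Upper}
The estimate
\begin{align}
\label{Eq:Upper}
\Prob(y\in V_t)\leq Ce^{\gamma t}\sum_{x\in\eta_0}e^{-\theta|x-y|}
\end{align}
holds for all $y$ and $t$ in each of the following cases:
\begin{itemize}
\item[(i)] $0<\theta\leq1$ and $\gamma=C(q\theta^2+q^2)$;
\item[(ii)] $\theta=\sqrt{2\lambda/q}$ and $\gamma=(2+o(1))\lambda=(1+o(1))\theta v$.
\end{itemize}
Case (ii) also holds on tori of side $L\geq1/q$, with the torus distance.
\end{lem}
\begin{proof}
Let $f(x):=e^{-\theta|x-y|}$. Convexity of the norm gives $f(x+z)\leq f(x)e^{-\theta u\cdot z}$ for some $u=u(x)$ with $|u|\leq1$. Hence $\Delta f\leq(\theta^2+\theta^4)f$. We take $h:=(1+\alpha\chi)\bar f$ with $\alpha\leq Cq$. Then $W(\eta_0)\leq C\sum_{x\in\eta_0}f(x)$, and $W(\eta)\geq c$ if $y\in\eta$. By optional stopping it suffices to show $\mathcal LW\leq\gamma W$.

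We choose either $\Psi=0$ or $\Psi=\Phi$. In both cases Lemma \ref{Lem:Lift} and Eq.~(\ref{Eq:Phi_Equation}) give
\begin{align}
\label{Eq:Drift}
\mathcal LW(\eta)\leq\sum_{a\in P(\eta)}\Big\{\mathcal L_1h(a)+q\chi(a)\sum_{a'\sim a}\big(h(a')-\Psi(a,a')\big)\Big\}.
\end{align}
In case (i) take $\Psi=0$ and $\alpha=Aq$ with a large constant $A$. By Eq.~(\ref{Eq:Free}), the edge terms are then negative and the vertex terms are at most $C(q\theta^2+q^2)h(a)$.

In case (ii) fix $\delta>0$ and let $\alpha:=(1+\delta)\lambda/(2dq)$ and $\gamma:=(2+2\delta)\lambda$. By Eq.~(\ref{Eq:Free}), $\mathcal L_1h\leq\gamma h\leq h/\tau$ for small $q$. Let $\Psi=\Phi$ be the pair correction on the scale $s$. By Eq.~(\ref{Eq:Tail}), apart from a negligible event the walks move by at most $s\ell^2$ before time $\tau$. This changes $h$ by a factor $1+O(\ell^{-2})$. Restricting Eq.~(\ref{Eq:Phi}) to $\sigma\leq\tau/\ell^2$ and using Eq.~(\ref{Eq:Fertile}), we obtain for $a'\sim a$
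\begin{align*}
h(a')-\Phi(a,a')\leq h(a')\big(\Prob_{a,a'}(\sigma>\tau/\ell^2)+C\ell^{-2}\big).
\end{align*}
By Lemma \ref{Lem:Survival}, the term of an edge $a$ in Eq.~(\ref{Eq:Drift}) is thus at most
\begin{align*}
\Big(-2p\alpha+(1+o(1))\frac{\lambda}{dq}\Big)\bar f(a)\leq0.
\end{align*}
Finally we retain the contribution of the matched pairs, which was dropped in Eq.~(\ref{Eq:Drift}). Since $\gamma\leq1/\tau$,
\begin{align*}
\mathcal LW(\eta)\leq\gamma\sum_{a\in P(\eta)}h(a)-\frac1\tau\sum_{\{a,b\}\in M}\Phi(a,b)\leq\gamma W(\eta).
\end{align*}

On the torus we replace $f$ by its periodization. It satisfies the same inequalities and is at most $Ce^{-\theta\dist(x,y)}$. Up to a negligible event, the walks do not wrap around before time $\tau$, so the proof is unchanged.
\end{proof}

The second application shows that the density becomes small, whatever the initial configuration. Its proof is given in Appendix \ref{App:Density}.

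\begin{lem}
\label{Lem:Density}
For $\ell\leq r\leq R$ and $y\in\mathbb R^d$ let
\begin{align*}
K_r(\eta,y):=\sum_{a\in P(\eta)}e^{-|a-y|/(r\ell^2)},\qquad T_r:=\ell^4r^d/q,\qquad m:=\ell^{2d+1}.
\end{align*}
Then $\Prob(K_r(\eta_t,y)>m)$ is negligible, uniformly in $r$, $y$ and $t\geq T_r$.
\end{lem}

\section{Lineages in an arbitrary Environment}
A \emph{lineage} $X_t\in P(\eta_t)$ follows a given particle. When this particle dies at a vertex $y$, the lineage is \emph{transferred} to an edge particle containing $y$, chosen by a fixed rule. Let $N_t$ be the number of transfers up to time $t$. A lineage jumps at rate at most $2$, by a distance of at most $1$. The transfers are its only source of drift, and we will show that they are rare up to the time
\begin{align*}
t_*:=T_R=\ell^2/q^2\gg1/\lambda.
\end{align*}

\begin{lem}
\label{Lem:Lineage}
We have $\Prob(X_t\text{ is an edge})\leq C(q+e^{-ct})$ and $\E N_t\leq C(1+qt)$. Furthermore
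\begin{align*}
\E\sup_{t'\leq t}|X_{t'}-X_0|\leq C\sqrt{1+qt}+\E N_t.
\end{align*}
\end{lem}
\begin{proof}
Suppose that $X$ is an edge containing $y$. With probability at least $c$, during the next unit of time there is no ring at $y$, no plus ring at a neighbour of $y$, and a minus ring at every neighbour of $y$. The lineage then ends at $\{y\}$. So the sojourns of $X$ in the set of edges have uniform exponential tails. New sojourns begin at rate at most $2dq$, which gives the first bound. Transfers occur only from edges, at rate at most $2$, which gives the second. After subtracting the displacements due to transfers, $X$ is a martingale with expected quadratic variation at most $C(1+qt)$. This gives the third.
\end{proof}

\subsection{Control of the Collisions}
Let $D_\rho(I)$ be the number of deaths during the time interval $I$ of particles which are within distance $\rho$ of $X$ just before the ring. This includes the deaths which cause a transfer.

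\begin{lem}
\label{Lem:Deaths}
For $\ell^{2d+2}\leq\rho\leq R/8$ we have $\E D_\rho([T_{8\rho},t_*])\leq\ell^C\rho^{d-2}$.
\end{lem}
\begin{proof}
By a dyadic decomposition into at most $C\ell$ intervals, it suffices to consider $I=[T_r,\min\{2^dT_r,t_*\}]$ with $8\rho\leq r\leq R$. Let $K_t:=K_r(\eta_t,X_t)$. We always have $K_t\leq C(r\ell^2)^d$, and $|X_t-X_0|\leq q^{-3}$ outside a negligible event. Lemma \ref{Lem:Density} and a union bound over the position of $X_t$ show that, for $t\in I$,
\begin{align}
\label{Eq:K}
\E[K_t;K_t>m]\text{ is negligible},\qquad \E K_t\leq2m.
\end{align}
Let $K'_t$ be the contribution of the edges to $K_t$. Each edge particle leaves at rate $2p$. New edges arrive with weighted rate at most $CqK_t$. A jump of $X$ changes the weights by a factor $1+O(1/r)$. So the drift of $K'_t$ is at most $CqK_t-K'_t$, and
\begin{align}
\label{Eq:K_Edges}
\E\int_IK'_t\,\mathrm dt\leq Cm(1+q|I|).
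\end{align}

Let $G$ be the lattice Green function if $d\geq3$, and $G:=1$ if $d=2$. Let $0\leq\vartheta\leq1$ be smooth, equal to $1$ for $|z|\leq\frac12$ and to $0$ for $|z|\geq1$. Define
\begin{align*}
g(z):=\min\{1,C_0\rho^{d-2}G(z)\vartheta(z/r)\},
\end{align*}
where $C_0$ is such that $g=1$ on $B(2\rho)$. Since $\Delta G\leq0$, $G\leq C|z|^{2-d}$ and $|\nabla G|\leq C|z|^{1-d}$, we have
\begin{align*}
|\nabla g|\leq C/\rho,\qquad\Delta g\leq C\rho^{d-2}r^{-d}.
\end{align*}
For cells $a,b$ let $g(a,b)$ be the average of $g(y-z)$ over $y\in a$ and $z\in b$. We consider
\begin{align*}
H_t:=\sum_{b\in P(\eta_t)}g(X_t,b),\qquad 0\leq H_t\leq CK_t,
\end{align*}
and split its change at a ring into four successive steps.

\emph{Free moves.} If $|X_t-b|\leq2$, the term $g(X_t,b)$ remains equal to $1$. Otherwise no ring moves both cells, and Eq.~(\ref{Eq:Free}) applies to each variable separately. The resulting drift is at most $Cq\rho^{d-2}r^{-d}K_t$.

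\emph{Births} contribute a drift of at most $CqK'_t$.

\emph{Deaths} decrease $H_t$, and each death counted in $D_\rho$ decreases it by $1$.

\emph{A transfer} increases $H_t$ by at most $CK_t/\rho$, which is at most $\frac12$ when $K_t\leq m$. Each transfer is accompanied by a death counted in $D_\rho$.

Taking expectations and using Eq.~(\ref{Eq:K}) and Eq.~(\ref{Eq:K_Edges}), we find
\begin{align*}
\tfrac12\E D_\rho(I)\leq Cm\big(1+q\rho^{d-2}r^{-d}|I|+q^2|I|\big)\leq Cm\ell^4\rho^{d-2}.
\end{align*}
\end{proof}

We call a lineage \emph{crowded} if another particle lies within distance $r_0:=s\ell^2$ of it.

\begin{cor}
\label{Cor:Crowded}
We have $\E N_{t_*}\leq\ell^C$. The expected number of integers $0\leq n\leq t_*/(2\tau)$ for which $X$ is crowded at time $n\tau$ is at most $\ell^Cs^{2d-4}$.
\end{cor}
\begin{proof}
For the first statement take $\rho=\ell^{2d+2}$. Use Lemma \ref{Lem:Lineage} before time $T_{8\rho}$ and Lemma \ref{Lem:Deaths} afterwards.

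For the second take $\rho=2r_0\ell^2$, which is at most $R/8$ by Eq.~(\ref{Eq:Scales}). There are at most $\ell^Cs^{d-2}$ values of $n$ with $n\tau<T_{8\rho}$. If $X$ is crowded at a later time $n\tau$, apply Lemma \ref{Lem:Meeting} with $r=r_0$ to $X_{n\tau}$ and the nearby particle. When their free walks become incompatible, one of the two particles must have died. Until the first such death, $X$ follows its free walk. Hence $D_\rho((n\tau,n\tau+\ell^4\tau])\geq1$ with conditional probability at least $cr_0^{2-d}/\ell$. Each death is counted for at most $\ell^4+1$ values of $n$, so Lemma \ref{Lem:Deaths} completes the proof.
\end{proof}

\begin{lem}
\label{Lem:Apart}
Two lineages which start at distance at least $s/\ell^3$ coincide at some time before $t_*$ with probability $o(1)$.
\end{lem}
\begin{proof}
Let $\rho:=\sqrt s$ and $R':=q^{-1/2}\ell^2$. By Lemma \ref{Lem:Lineage} and Corollary \ref{Cor:Crowded}, with probability $1-o(1)$ neither lineage moves by more than $R'/8$ before time $t_*$. We may therefore assume that their initial distance is at most $R'/2$, and stop them when their distance leaves $(\rho,R')$.

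Let $G$ be the Green function if $d\geq3$. For $d=2$ let $G$ be a constant minus the potential kernel, chosen such that $G\geq0$ on $B(R'+5)$ and $G(z)=\frac2\pi\log(R'/|z|)+O(1)$. Extend $G$ to pairs of cells by averaging, as above. By Eq.~(\ref{Eq:Free}), the stopped process $G(X_t,X'_t)$ is a martingale apart from the transfers, and each transfer changes it by at most $C\rho^{1-d}$. By optional stopping and Corollary \ref{Cor:Crowded}, the distance reaches $\rho$ before time $t_*$ with probability at most
\begin{align*}
C(\rho\ell^3/s)^{d-2}+\ell^C/\rho\quad\text{if }d\geq3,\qquad\qquad O(\log\ell/\ell)\quad\text{if }d=2.
\end{align*}
Both bounds tend to zero.
\end{proof}

\section{Branching Lineages and their Speed}
We first describe the evolution of a single vacancy during a time window of length $\tau$. Let $\zeta_t$ be the FA-1f process with $\zeta_0=\{0\}$. Suppose that it stays in $B(r_0/4)$ up to time $\tau$. We call the outcome \emph{single} if $\zeta_\tau=\{z\}$, and \emph{double} if $\zeta_\tau=\{z,z'\}$ with $|z-z'|\geq s/\ell^3$. Every other outcome, including an exit from the ball, is a \emph{failure}.

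\begin{lem}
\label{Lem:Window}
We have $\Prob(\text{double})=(1+o(1))\lambda\tau$ and $\Prob(\text{failure})=o(\lambda\tau)$. Furthermore $\E[z;\text{single}]=0$ and $\E[z_iz_j;\text{single}]=(\delta_{ij}+o(1))s^2$.
\end{lem}
\begin{proof}
An exit from the ball has negligible probability, by Lemma \ref{Lem:Upper}(i) with $\theta=1/s$.

Until the first fertile ring, $P(\zeta_t)$ consists of one free walk $Y_t$. A free walk started at a vertex is on an edge at time $t$ with probability at most $Cq$, and with probability $(1+o(1))dq$ if $t\geq\ell$. The probability that it is on an edge at time $t\leq\tau$ and has already met a fertile ring is at most $Cq^2(1+q\tau)=o(q)$. Hence the time of the first birth has density at most $Cq^2$. On $[\ell,\tau]$ it has density $(1+o(1))dq^2$ for each of the $4d-2$ possible newborns.

After this birth, and in the absence of further fertile rings, the two particles follow their free walks until the time $\sigma$. At that time exactly one of them dies, and the other continues as a free walk. By Eq.~(\ref{Eq:Fertile}), the probability of two fertile rings before time $\tau$ is at most $Cq^2\tau\cdot qs^2=o(\lambda\tau)$. A first birth in $[0,\ell]\cup[\tau-\tau/\ell^2,\tau]$ also has probability $o(\lambda\tau)$. Integrating Lemma \ref{Lem:Survival} over the time of the birth, we find that both $\Prob(\text{double})$ and $\Prob(|P(\zeta_\tau)|\geq2)$ equal $(1+o(1))\lambda\tau$. By Lemma \ref{Lem:Lineage}, $P(\zeta_\tau)$ is a single edge with probability at most $Cq=o(\lambda\tau)$. This proves the first two claims.

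The mean of $z$ vanishes by symmetry. The martingale $Y$ has covariance $(\delta_{ij}+o(1))s^2$ at time $\tau$, and $\E|Y_\tau|^4\leq Cs^4$ by Eq.~(\ref{Eq:Tail}). Outside an event of probability at most $Cqs^2\leq C\ell^{-20}$, the outcome is single with $z=Y_\tau$. Since $|z|\leq s\ell^2$, the last claim follows.
\end{proof}

\begin{lem}
\label{Lem:Step}
For $\delta>0$ and sufficiently small $q$ there exists $t_1>0$ such that, for every finite $\eta_0$, every $x\in\eta_0$ and every unit vector $e\in\mathbb R^d$,
\begin{align*}
\E\,\dist(x+vt_1e,\eta_{t_1})\leq\delta vt_1.
\end{align*}
\end{lem}
\begin{proof}
Let $T$ be large, depending only on $\delta$ and $d$. Set $t_1:=\tau\lfloor T/(\lambda\tau)\rfloor$ and $\xi:=\sqrt{q/\lambda}$. Then $vt_1=(\sqrt2\,T+o(1))\xi$ and $t_1\leq t_*/2$.

\emph{A branching random walk.} We start with one individual at $x$. In each window $[n\tau,(n+1)\tau]$, every individual receives an independent copy of $\zeta$. It moves by $z$ if the outcome is single, splits into two individuals displaced by $z$ and $z'$ if it is double, and stays in place otherwise. The expected population at time $t_1$ is at most a constant $C_T$.

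We measure time in units of $1/\lambda$ and space in units of $\xi$. We have $s^2/\xi^2=\lambda\tau$, and the steps are bounded by $r_0=o(\xi)$. By Lemma \ref{Lem:Window}, the genealogy converges to a Yule tree of rate one. By Donsker's theorem, the motions along its branches converge to independent standard Brownian motions. In the limiting branching Brownian motion, the maximal displacement in direction $e$ at time $T$, divided by $T$, tends to $\sqrt2$ in probability as $T\to\infty$ \cite{Bra}. The transverse coordinates of the maximizing particle are Gaussian with variance $T$. Thus, for large $T$ and then small $q$, with probability at least $1-\delta$ some individual is within distance $\delta vt_1$ of $x+vt_1e$ at time $t_1$. This is uniform in $e$ by compactness.

\emph{The coupling.} We attach a lineage of $\eta_t$ to each individual, beginning with a particle which contains $x$. An individual is \emph{good} in a window if, at the start of the window, its lineage is a vertex and is not crowded. For a good individual we start $\zeta$ at the position of its lineage and run it with the clocks of $\eta_t$, until it leaves the ball of radius $r_0/4$. For all other individuals we use independent clocks. As long as the lineages are distinct, the good ones are more than $r_0$ apart. So the copies of $\zeta$ use disjoint clocks and are independent, given the past.

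Consider a good individual. By Lemma \ref{Lem:Upper}(i) with $\theta=1/s$, the process started from all the other vacancies stays outside the ball of radius $r_0/2$ around the initial position of its lineage during the window, apart from a negligible event. If neither this event nor a failure occurs, $\eta_t$ is the union of that process and the copy of $\zeta$. For a single outcome, the lineage then makes the same step as the individual. For a double outcome it ends at one of the two vacancies, and we start a new lineage at the other. The new lineage is at distance at least $s/\ell^3$ from all existing ones.

We abandon the coupling, and continue with independent copies, as soon as one of the following happens:
\begin{itemize}
\item[(a)] a failure or one of the negligible events occurs;
\item[(b)] a lineage is an edge at a time $n\tau$ with $n\geq1$;
\item[(c)] two lineages coincide;
\item[(d)] an individual which is not good has a double outcome.
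\end{itemize}
There are at most $T/(\lambda\tau)$ windows, and $q=o(\lambda\tau)$. So (a) and (b) have probability $o(1)$ by Lemmas \ref{Lem:Window} and \ref{Lem:Lineage}. The number of lineages is tight, so (c) has probability $o(1)$ by Lemma \ref{Lem:Apart}, applied at the starting time of each lineage. Corollary \ref{Cor:Crowded}, applied at the same times, bounds the expected total number of steps made by individuals which are not good, before the coupling is abandoned, by $C_T\ell^Cs^{2d-4}$. Therefore (d) has probability at most
\begin{align*}
C_T\ell^Cqs^{2d-2}\leq C_T\ell^{C-2k}.
\end{align*}

In a window in which it is not good, an individual moves by at most $r_0$. Its lineage moves by at most $Cs+\ell^C\leq r_0$ in conditional expectation, by Lemma \ref{Lem:Lineage} and Corollary \ref{Cor:Crowded}. The sum of all discrepancies between individuals and lineages thus has expectation at most
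\begin{align*}
C_T\ell^Cs^{2d-3}=C_T\ell^{C-k}q^{-1/2}.
\end{align*}
We now fix $k$ larger than the exponents $C$ in the last two displays. Then (d) has probability $o(1)$ and the expected discrepancy is $o(\xi)$.

\emph{Conclusion.} With probability at least $1-2\delta$ we have $\dist(x+vt_1e,\eta_{t_1})\leq2\delta vt_1$. In any case this distance is at most $vt_1+1+|X_{t_1}-x|$, where $X$ is the initial lineage. For large $T$ we have
\begin{align*}
1+\E|X_{t_1}-x|\leq C\sqrt T\,\xi+\ell^C\leq\delta vt_1.
\end{align*}
The expected distance is therefore at most $5\delta vt_1$, and we rename $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{Th:Speed}}
\label{Subsec:Speed}
We fix $\delta:=\epsilon/20$, and $q$ so small that Lemma \ref{Lem:Step} applies and that $\gamma\leq(1+\delta)\theta v$ in Lemma \ref{Lem:Upper}(ii). From now on constants may depend on $q$. As in \cite{BCMRT}, we control exponential moments of the distance to the nearest vacancy.

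\begin{lem}
\label{Lem:Distance}
Consider the process on $\Z^d$ or on a sufficiently large torus, with an arbitrary non-empty $\eta_0$. If $\dist(y,\eta_0)\leq(1-3\delta)vt$, then for all $j\geq0$
\begin{align*}
\Prob\Big(\sup_{t\leq t'\leq t+1}\dist(y,\eta_{t'})\geq j\Big)\leq Ce^{-cj},\qquad\Prob(y\notin V_{t+j})\leq Ce^{-cj}.
\end{align*}
\end{lem}
\begin{proof}
Write $\mathsf d_t:=\dist(y,\eta_t)$, and let $x$ be a vacancy of $\eta_0$ closest to $y$. Suppose first that $\mathsf d_0\geq vt_1$, and let $e$ point from $x$ to $y$. Then
\begin{align*}
\mathsf d_{t_1}\leq\mathsf d_0-vt_1+Q,\qquad Q:=\dist(x+vt_1e,\eta_{t_1}).
\end{align*}
Following a lineage from $x$, we see that $Q$ is dominated by a constant plus a Poisson variable of mean $2t_1$. Up to an arbitrarily small probability, $Q$ is determined by the initial configuration and the clocks in a fixed large box around $x$. Lemma \ref{Lem:Step} therefore gives $\E Q\leq2\delta vt_1$ also for infinite configurations and on large tori. For sufficiently small $\beta>0$ it follows that
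\begin{align}
\label{Eq:Contraction}
\E e^{\beta\mathsf d_{t_1}}\leq e^{-\beta(1-3\delta)vt_1}e^{\beta\mathsf d_0}.
\end{align}
If $\mathsf d_0<vt_1$, the lineage gives $\E e^{\beta\mathsf d_{t_1}}\leq C$. Iterating these two bounds $\lfloor t/t_1\rfloor$ times, and following a lineage for the remaining time, we obtain $\E\sup_{t\leq t'\leq t+1}e^{\beta\mathsf d_{t'}}\leq C$. This proves the first claim.

If $\mathsf d_0<vt_1$, then $y\in V_{t_1}$ with probability at least $c$. Indeed, it suffices that the plus clocks ring in order along a path from $x$ to $y$, and that no minus clock on this path rings. Together with Eq.~(\ref{Eq:Contraction}), this shows for a large constant $A$ and every $\eta_0$ that
\begin{align*}
\E\big[e^{\beta\mathsf d_{t_1}}+A;\ y\notin V_{t_1}\big]\leq(1-c)\big(e^{\beta\mathsf d_0}+A\big).
\end{align*}
Iterating this bound from time $t$ onwards proves the second claim.
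\end{proof}

Let $\eta_0$ be finite and non-empty. Summing Eq.~(\ref{Eq:Upper}) over $y$ shows that the probability of $V_n\not\subset B((1+2\delta)vn)$ decays exponentially in $n$. Lemma \ref{Lem:Distance} with $t=(1-\delta)n$ and $j=\delta n$ shows the same for $B((1-5\delta)vn)\not\subset V_n$. The Borel-Cantelli lemma and the monotonicity of $V_t$ complete the proof of Theorem \ref{Th:Speed}.

\subsection{Proof of Theorem \ref{Th:Equilibrium}}
We use the restricted chain argument of \cite[Section 3]{BCMRT}, together with the following result stated there. Let $A\subset\Z^d$ be finite and connected. Consider FA-1f in $A$ with no vacancies outside, and with the measure $\mu$ conditioned on the presence of a vacancy. Its Dirichlet form satisfies the logarithmic Sobolev inequality
\begin{align}
\label{Eq:LSI}
\mathrm{Ent}(f^2)\leq C|A|\,\mathcal D_A(f),
\end{align}
with $C$ independent of $A$.

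Let $j:=\lceil\log^2t\rceil$ and tile $\Z^d$ by cubes of side $3j$. Let $\Lambda$ be the union of the cubes which meet $B((1-\frac\epsilon2)vt)$. By Lemma \ref{Lem:Distance}, with probability tending to one every cube of $\Lambda$ contains a vacancy throughout $[t-\sqrt t,t]$. Call this event $\mathcal G$.

Let $\hat\eta$ be the FA-1f chain in $\Lambda$, with no vacancies outside, in which we suppress every move that would remove the last vacancy of a cube. It is reversible for the measure $\hat\mu$ obtained by conditioning $\mu$ on a vacancy in every cube. The total variation distance between $\hat\mu$ and $\mu$ on $\Lambda$ is at most $|\Lambda|p^{j^d}\to0$. The Dirichlet form of $\hat\eta$ dominates that of the product of the chains in the individual cubes. By Eq.~(\ref{Eq:LSI}) and tensorization, $\hat\eta$ satisfies a logarithmic Sobolev inequality with constant $Cj^d$. Hence, from any initial state, its relative entropy after time $\sqrt t$ is at most $C|\Lambda|e^{-c\sqrt t/j^d}$, see \cite{DS}. By Pinsker's inequality its distance from $\hat\mu$ tends to zero.

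We start $\hat\eta$ at time $t-\sqrt t$ from $\eta_{t-\sqrt t}\cap\Lambda$ and use the same clocks for both processes. On $\mathcal G$, a ring at a site $x$ not adjacent to $\Lambda^c$ has the same effect on both, provided that they agree on the cube of $x$ and on the neighbours of $x$. A disagreement can therefore reach $B((1-\epsilon)vt)$ only along a time ordered chain of at least $n:=\lceil ct/j\rceil$ rings, with consecutive sites at distance at most $Cj$. The probability that such a chain exists is at most $|\Lambda|(Cj^d\sqrt t)^n/n!$, which tends to zero. This proves Theorem \ref{Th:Equilibrium}.

\subsection{Proof of Theorem \ref{Th:Mixing}}
The torus has diameter at most $\sqrt dL/2$. Let $t:=\sqrt dL/(2(1-3\delta)v)$ and $j:=\lceil\log^2L\rceil$, and partition the torus into boxes with sides between $3j$ and $6j$. By Lemma \ref{Lem:Distance}, with probability tending to one every box contains a vacancy throughout $[t,t+\sqrt L]$, uniformly in $\eta_0$. On this event the process coincides with the corresponding restricted chain during that interval. As in the previous subsection, the restricted chain reaches equilibrium within time $\sqrt L$. This gives the upper bound.

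For the lower bound let $\eta_0=\{0\}$, and consider the ball of radius $j$ around a point at maximal distance from the origin. In equilibrium this ball contains a vacancy with probability tending to one. By Lemma \ref{Lem:Upper}(ii), the probability that it meets $V_t$ for $t=(1-\epsilon)\sqrt dL/(2v)$ tends to zero. This proves Theorem \ref{Th:Mixing}.

\appendix

\section{Estimates for a Pair of free Walks}
\label{App:Pair}
\begin{proof}[Proof of Lemma \ref{Lem:Meeting}]
By Eq.~(\ref{Eq:Fertile}) and $r\leq R$ we have $\Prob_{a,b}(\sigma'\leq\tau_r)\leq Cqr^2\leq Cr^{2-d}/\ell^2$. By Eq.~(\ref{Eq:Tail}), the confinement fails with negligible probability. It therefore suffices to show $\Prob_{a,b}(\sigma\leq\tau_r)\geq cr^{2-d}/\ell$.

While their distance exceeds $2$, the walks use different clocks and can be coupled with independent walks. For each of the independent walks consider the vertex it visited last, or, during an initial stay on an edge, the vertex it will visit first. The difference of these two vertices is a lazy simple random walk, whose steps are independent of the times at which they occur. With probability at least $\frac12$ it makes at least $cr^2$ steps before time $\tau_r/2$. Within that many steps it hits the origin with probability at least $cr^{2-d}/\log r$, and at that moment the two cells are within distance $1$. Thus $Y$ and $Y'$ come within distance $2$ before time $\tau_r/2$ with probability at least $cr^{2-d}/\ell$.

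From there, a bounded number of prescribed moves makes them incompatible. First, minus rings bring both walks to vertices. Next, one of them is moved towards the other by pairs of a plus and a minus ring, until their $|\cdot|_1$-distance is at most $2$. If it equals $2$, we use a plus ring at a common neighbour, followed by a minus ring at one of the two original vertices. Plus rings are prescribed only when both walks are on vertices. So this sequence occurs within time $1/q$ with probability at least $c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:Survival}]
Let $\Omega:=\{z\in\Z^d:|z|_1\geq2\}$, and let $n(z)$ be the number of neighbours of $z\in\Omega$ with $|\cdot|_1$-norm one. Let $Z_u$ be the walk on $\Omega$ which jumps to each neighbour in $\Omega$ at rate $1$ and is killed at rate $\frac23n(z)$. We denote its survival probability up to time $u$ by $S_u(z)$, and set
\begin{align*}
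J(u):=\tfrac23\sum_{z\in\Omega}n(z)S_u(z).
\end{align*}

\emph{Reduction to $Z$.} We ignore the plus rings which move one walk while the other is on an edge. Such a ring occurs before time $\tau$ with probability at most $Cqs^2\leq C\ell^{-20}$.

Two edges with a common endpoint are next moved by a minus ring at one of their three sites. The middle site, chosen with probability $\frac13$, sends them to their outer endpoints. The other two sites make them incompatible. Now consider two vertices with difference $z\in\Omega$. They have $n(z)$ common neighbours, and a plus ring at one of these leads to the situation just described. A plus ring at a neighbour of only one of them moves that walk to this neighbour with probability $\frac12$, and otherwise returns it to its vertex. Consequently, if we count only the time during which both walks are on vertices, their difference is $Z$ run at speed $q$, and killing corresponds to $\sigma$.

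The omitted time has mean at most $Cs^2$, so it exceeds $\ell^{-10}/q$ with probability at most $C\ell^{-10}$. The probability that an excursion starts during a given interval of counted time of length $\ell^{-10}/q$ is also at most $C\ell^{-10}$. Up to an error $O(\ell^{-10})$, the pair at time $t$ is therefore described as follows. With probability $\frac23$ it becomes incompatible at its first move. Otherwise it either consists of two vertices with difference $Z_{qt}$, or has become incompatible because $Z$ was killed. Here $Z_0$ is the difference of the outer endpoints of $a$ and $a'$.

Each $z\in\Omega$ has $n(z)$ representations as a difference of two unit lattice vectors. By symmetry we thus obtain
\begin{align}
\label{Eq:J}
dq^2\sum_{a'\sim a}\Prob_{a,a'}(\sigma>t)=\frac{q^2}3\sum_{z}n(z)S_{qt}(z)+o(\lambda)=\frac{q^2}2J(qt)+o(\lambda).
\end{align}
The Dirichlet form of $Z$ is at least $\frac23$ times that of simple random walk, applied to the extension by zero. Nash's inequality \cite{CKS} therefore gives $\Prob(Z_u=z)\leq Cu^{-d/2}$. Since $qt\geq s^2/\ell^2$, we get $\Prob(|Z_{qt}|<s/\ell^3)\leq C\ell^{-2d}$. So the additional requirement in the lemma changes Eq.~(\ref{Eq:J}) only by $o(\lambda)$.

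\emph{Asymptotics of $J$.} For $\gamma>0$ let $\varphi_\gamma(z)$ be the Laplace transform at $\gamma$ of the killing time of $Z$ started at $z$, extended by $1$ outside $\Omega$. With the weights of Eq.~(\ref{Eq:Capacity}), it solves the Euler-Lagrange equation of
\begin{align*}
\kappa(\gamma):=\min\Big\{\sum_{\{z,z'\}}w_{zz'}\big(\varphi(z)-\varphi(z')\big)^2+\gamma\sum_{z\in\Omega}\varphi(z)^2:\ \varphi=1\text{ outside }\Omega\Big\}.
\end{align*}
Summation by parts gives
\begin{align*}
\kappa(\gamma)=\tfrac23\sum_zn(z)\big(1-\varphi_\gamma(z)\big)=\int_0^\infty\gamma e^{-\gamma u}J(u)\,\mathrm du.
\end{align*}
For $d\geq3$ we have $\kappa(\gamma)\to\kappa_d$ as $\gamma\to0$. Since $J$ is non-increasing, $J(u)\to\kappa_d$ as $u\to\infty$.

For $d=2$ we compare with the problem with unit weights and the single constraint $\varphi(0)=1$. Its minimum is
\begin{align*}
\frac1{(\gamma-\Delta)^{-1}(0,0)}\sim\frac{4\pi}{\log(1/\gamma)}.
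\end{align*}
In either problem, an admissible function $\varphi\geq0$ whose energy tends to zero converges to $1$ on $\{|z|_1\leq2\}$. A truncation $\min\{1,(1+o(1))\varphi\}$ then equals $1$ on this set. It is admissible for both problems, and its two energies differ by $O(\gamma)$. We apply this first to the minimizer of the comparison problem and then to $\varphi_\gamma$, and obtain $\kappa(\gamma)\sim4\pi/\log(1/\gamma)$. Karamata's Tauberian theorem for monotone functions gives $J(u)\sim4\pi/\log u$. Finally, $\log(qt)=(1+o(1))\ell$ by Eq.~(\ref{Eq:Scales}).

In both cases the right hand side of Eq.~(\ref{Eq:J}) equals $(1+o(1))\lambda$.
\end{proof}

\section{A priori Bound on the Density}
\label{App:Density}
\begin{proof}[Proof of Lemma \ref{Lem:Density}]
By the Markov property it suffices to consider the time $T:=T_r$. Let $S:=r\ell^2$ and $\gamma:=c_1qr^{-d}/\ell$, with a constant $c_1>0$ chosen below. Then
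\begin{align*}
\gamma\geq c_1q^2\ell,\qquad\gamma\tau_r=o(1),\qquad\gamma T=c_1\ell^3.
\end{align*}

\emph{The one-particle weight.} For $0\leq t\leq T$ define
\begin{align*}
F(x):=\exp\Big(-\sqrt{1+|x-y|^2/S^2}\Big),\qquad u_t:=e^{-\gamma(T-t)}e^{(T-t)q\Delta/2}F.
\end{align*}
The function $F$ satisfies $F(x)\leq e^{|x-x'|/S}F(x')$ and $|\Delta F|\leq CS^{-2}F$. Both properties are preserved by convolution, so they hold for $u_t$. In particular
\begin{align*}
|\partial_tu_t|\leq\frac{u_t}{4\tau_r},\qquad\sum_xu_t(x)\leq CS^de^{-\gamma(T-t)}.
\end{align*}
Let $U_t:=(1+Aq\chi)\bar u_t\leq1$ with a large constant $A$. By Eq.~(\ref{Eq:Free}) and $q^2=o(\gamma)$,
\begin{align*}
(\partial_t+\mathcal L_1)U_t\leq2\gamma U_t-\tfrac A2q\chi U_t.
\end{align*}
We set $h_t:=\log(1+U_t)\leq1$, and omit the index $t$ where convenient. Using $e^x-1\geq x+x^2/3$ for $|x|\leq1$, and $h/2\leq U/(1+U)\leq h$, we obtain
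\begin{align}
\label{Eq:One_Particle}
(\partial_t+\mathcal L_1)h(a)+\frac13\sum_\omega\nu_\omega\big(h(\omega a)-h(a)\big)^2\leq2\gamma h(a)-\frac A4q\chi(a)h(a).
\end{align}
Moreover $|\partial_th|\leq h/(4\tau_r)$, and hence $\mathcal L_1h\leq h/\tau_r$.

\emph{The pair weight.} For each fixed $t$ let $\Phi_t$ be the pair correction of $h_t$ on the scale $r$. Set $\Psi_t:=\frac12(\Phi_t+\Phi_t^2)$, so that $\Phi/2\leq\Psi\leq\Phi$. By Eq.~(\ref{Eq:Phi}), $\Phi_t$ is Lipschitz in $t$ with $|\partial_t\Phi|\leq\Phi/(4\tau_r)$. On compatible pairs Eq.~(\ref{Eq:Phi_Equation}) gives
\begin{align*}
\sum_\omega\nu_\omega(\Psi^\omega-\Psi)=\frac{\Phi+2\Phi^2}{2\tau_r}+\frac12\sum_\omega\nu_\omega(\Phi^\omega-\Phi)^2.
\end{align*}
Since $|\Psi^\omega-\Psi|\leq\frac32|\Phi^\omega-\Phi|$, it follows that
\begin{align}
\label{Eq:Two_Particles}
\partial_t\Psi+\sum_\omega\nu_\omega(\Psi^\omega-\Psi)\geq\frac\Psi{2\tau_r}+\frac15\sum_\omega\nu_\omega(\Psi^\omega-\Psi)^2.
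\end{align}

\emph{The exponential moment.} Let $W_t$ be the functional of Eq.~(\ref{Eq:W}) built from $h_t$ and $\Psi_t$. For fixed $\eta$ it is a minimum of finitely many Lipschitz functions of $t$. For almost every $t$, its derivative can therefore be computed with an optimal matching $M$ held fixed.

For each $\omega$, at most $C$ summands in Eq.~(\ref{Eq:Delta}) are non-zero, and each has modulus at most $1$. For a small constant $\beta>0$ we thus have $e^{\beta\delta_\omega}-1\leq\beta\delta_\omega+\beta^2\delta_\omega^2$, where $\delta_\omega^2$ is at most $C$ times the sum of the squares of these summands. For small $\beta$, the squares from the first two sums in Eq.~(\ref{Eq:Delta}) are absorbed by Eq.~(\ref{Eq:One_Particle}) and Eq.~(\ref{Eq:Two_Particles}). The birth terms and their squares contribute at most $Cq\sum_{a\in P(\eta)}\chi(a)h(a)$. For large $A$ this is absorbed by Eq.~(\ref{Eq:One_Particle}) as well. Hence
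\begin{align}
\label{Eq:Exponential}
\beta^{-1}e^{-\beta W}(\partial_t+\mathcal L)e^{\beta W}\leq2\gamma\sum_{a\in P(\eta)}h(a)-\frac1{2\tau_r}\sum_{\{a,b\}\in M}\Psi(a,b).
\end{align}

The function $h$ varies by a bounded factor over distances of order $S$. Lemma \ref{Lem:Meeting} therefore gives $\Psi(a,b)\geq cr^{2-d}\ell^{-1}(h(a)+h(b))$ whenever $|a-b|\leq r$. Partition $\mathbb R^d$ into cubes of diameter $r$, and pair the particles within each cube, leaving at most one of them unmatched. Comparing the optimal matching $M$ with this one yields
\begin{align*}
\sum_{\{a,b\}\in M}\Psi(a,b)\geq\frac{c_2r^{2-d}}\ell\Big(\sum_{a\in P(\eta)}h(a)-Cr^{-d}\sum_xu_t(x)\Big),
\end{align*}
where $c_2>0$ does not depend on $c_1$. With $c_1:=c_2/4$, the right hand side of Eq.~(\ref{Eq:Exponential}) is at most $C\gamma\ell^{2d}e^{-\gamma(T-t)}$. Furthermore $W_0(\eta_0)\leq CS^de^{-\gamma T}\leq1$ for every $\eta_0$. Integrating over $[0,T]$ gives
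\begin{align*}
\E\,e^{\beta W_T(\eta_T)}\leq e^{C\ell^{2d}}.
\end{align*}
By Lemma \ref{Lem:Lift} we have $W_T(\eta)\geq cK_r(\eta,y)$. Markov's inequality now yields $\Prob(K_r(\eta_T,y)>\ell^{2d+1})\leq e^{-c\ell^{2d+1}}$, which is negligible.
\end{proof}

\end{document}
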